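\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\B}{\mathcal{B}}

\begin{document}
\title[Typical $L^p$ isometries]{A short proof of Sherman's theorem on isometries between noncommutative $L^p$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sherman proved that an isometry $L^p(\M)\to L^p(\N)$ ($1\le p<\infty$, $p\ne2$) is built from a Jordan monomorphism, a positive projection and a partial isometry, provided that $\M$ has certain extension properties. He verified these properties for approximately semifinite algebras without a type $\mathrm{I}_2$ summand. We give a short proof of his theorem, in which the Jordan map comes from one quadratic inequality and the partial isometry from a $2\times2$ dilation. We then use Liouville's theorem to show that the extension properties are never needed. This classifies the isometries for arbitrary $\M$ and $\N$, without Gleason's theorem or any approximation by semifinite algebras.
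\end{abstract}

\maketitle

\section{Introduction}

For $p\neq2$, the only way to embed one classical $L^p$ space isometrically in another is to change variables and multiply by a weight. Yeadon \cite{Y1} found the corresponding statement for semifinite von Neumann algebras. Without a trace the problem is harder, because the projections of the algebra no longer supply vectors in the $L^p$ space. This note concerns Sherman's work \cite{S1} on that case.

Throughout, $\M$ and $\N$ are von Neumann algebras. An \emph{$L^p$ isometry} is a linear isometry $T:L^p(\M)\to L^p(\N)$, possibly not onto, with $1\le p<\infty$ and $p\ne2$. In the terminology of Watanabe and Sherman, $T$ is \textbf{typical} when
\begin{equation}\label{E:typical}
T(\varphi^{1/p})=w(\varphi\circ J^{-1}\circ P)^{1/p},\qquad\varphi\in\M_*^+,
\end{equation}
for a normal Jordan *-monomorphism $J:\M\to\N$, a normal positive projection $P$ of $\N$ onto $J(\M)$, and a partial isometry $w\in\N$ with $w^*w=J(1)$.

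\begin{question}[Sherman]\label{Q:main}
Must an $L^p$ isometry have the form \eqref{E:typical}?
\end{question}

This was known for semifinite $\M$ and for 2-isometries \cite{JRS}, and for surjective $T$ \cite{S2}. The main theorem of \cite{S1} adds a large class of domains. It involves the extension properties EP$p$ and the approximately semifinite (AS) algebras, which are defined in Sections \ref{S:p} and \ref{S:ep}.

\begin{theorem}[\cite{S1}, Theorem 1.2]\label{T:main} ${}$
\begin{enumerate}
\item Every $L^1$ isometry is typical.
\item If $\M$ has EP$1$, every positive $L^p$ isometry on $L^p(\M)$ is typical. If $\M$ also has EP$p$, positivity may be dropped.
\item If $\M$ is AS and has no type $\mathrm I_2$ summand, then $\M$ has EP$p$ for all $1\le p<\infty$.
\item Semifinite algebras, hyperfinite algebras and type $\mathrm{III}_0$ factors with separable predual are AS. So are direct sums of AS algebras, and tensor products of an AS algebra with a semifinite one.
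\end{enumerate}
\end{theorem}

Sections \ref{S:one}--\ref{S:ep} contain a complete proof. We keep Sherman's plan of passing from $T$ to a positive map between preduals, and shorten its execution in three places. The structure theorem of Bunce and Wright \cite{BW1}, on which \cite{S1} rests, is replaced by the elementary Lemma \ref{L:jordan}. The two polar decomposition computations of \cite{S1}, one for $p=1$ and one for $p>1$, are replaced by a single observation about positive and negative parts (Lemma \ref{L:w}). Finally, EP$p$ passes through a paving by continuity alone, with no duality. We use no result of \cite{S1}. Like \cite{S1}, we quote the Mackey--Gleason theorem for (3), and two theorems on type III algebras for (4).

For the purpose of describing isometries there is a larger saving: parts (3) and (4), and the deep theorems behind them, can be skipped. Sections \ref{S:auto} and \ref{S:converse} do not depend on Section \ref{S:ep}, and prove the following.

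\begin{theorem}\label{T:all}
Let $\M$ and $\N$ be arbitrary.
\begin{enumerate}
\item Every $L^p$ isometry is typical, with $P(1)=J(1)$.
\item For any $J,P,w$ as above with $P(1)=J(1)$, formula \eqref{E:typical} extends to a linear isometry.
\end{enumerate}
\end{theorem}

The first part answers Question \ref{Q:main}. The second answers the converse question of \cite{S1}, which is settled there for AS algebras. (The normalization of $P$ is forced by taking norms in \eqref{E:typical}.) To our knowledge the first part is new; the recent paper \cite{GHZ}, for instance, still obtains typicality from hyperfiniteness through Theorem \ref{T:main}. The second is close to work on the $L^p$ spaces of Jordan subalgebras in \cite{A} and \cite{JvL}.

\section{History and background}\label{S:background}

Since Banach \cite{B} and Lamperti \cite{L}, the first step in studying $L^p$ isometries has been to show that they respect disjoint supports. Yeadon \cite{Y1} turned the resulting map on support projections into a Jordan homomorphism. Junge, Ruan and Sherman \cite{JRS} showed in the same way that a 2-isometry is a module map, and then extrapolated from one exponent to the others. We borrow both ideas. The $L^1$ case is also treated by Kirchberg \cite{Ki}, and the extension property is due to Watanabe \cite{W}.

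We use Haagerup's spaces $L^p(\M)$, $0<p<\infty$; see \cite{Te} and \cite[Section 1]{JS} for the facts in this paragraph. Together with $\M$, they lie in the topological *-algebra of measurable operators affiliated with the core of $\M$. We identify $\M_*$ with $L^1(\M)$, so that $\varphi(a)=\operatorname{tr}(\varphi a)$. We also identify $L^p(e\M e)$ with $eL^p(\M)e$ for a projection $e$, and $L^p(M_2(\N))$ with the $2\times2$ matrices over $L^p(\N)$. Supports, denoted $s(\cdot)$, belong to $\M$. For $1\le p<\infty$ and $h,g\in L^p(\M)_+$:
\begin{itemize}
\item $\M h$ is dense in $L^p(\M)s(h)$;
\item if $0\le a_i\nearrow a$ in $\M$, then $a_ih\to ah$ and $ha_i\to ha$ in norm;
\item if $h\le g$, then $h^{1/2}=bg^{1/2}$ for a unique $b\in s(h)\M s(g)$;
\item $h^{it}\M g^{-it}\subset\M$ for real $t$, the powers being taken on the supports.
\end{itemize}

Call $x$ and $y$ \textbf{orthogonal} if $x^*y=xy^*=0$. We need two further results.

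\begin{theorem}[\cite{RX}]\label{T:clarkson}
For $p\ne2$, elements $x,y\in L^p(\M)$ are orthogonal if and only if
$\|x+y\|^p+\|x-y\|^p=2\|x\|^p+2\|y\|^p$. Hence $L^p$ isometries preserve orthogonality.
\end{theorem}

\begin{theorem}[\cite{R}, Lemma 3.2]\label{T:cont}
For $p,t>0$, the map $x\mapsto|x|^t$ is continuous from $L^p(\M)$ to $L^{p/t}(\M)$.
\end{theorem}

\section{$L^1$ isometries}\label{S:one}

The two lemmas of this section hold for any $p\in[1,\infty)$. Call a bounded linear map $S:L^p(\M)\to L^p(\N)$ \textbf{separating} if it preserves adjoints and sends orthogonal positive elements to orthogonal elements. Given such a map and a projection $e\in\M$, put
$$\bar e=\bigvee\{s(S(h)): h\in eL^p(\M)_+e\}.$$
The map $e\mapsto\bar e$ is increasing, and $e\perp f$ implies $\bar e\perp\bar f$.

\begin{lemma}\label{L:jordan}
Let $R:L^p(\M)\to L^p(\N)$ be positive and separating. There is a Jordan *-homomorphism $J:\M\to\N$ with $J(e)=\bar e$ for all projections $e$, and
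\begin{equation}\label{E:module}
R(ax+xa)=J(a)R(x)+R(x)J(a),\qquad a\in\M,\ x\in L^p(\M).
\end{equation}
\end{lemma}

\begin{proof}
Let $e$ be a projection, $f=1-e$, $h\ge0$ and $Y=R(ehf+fhe)$. For all real $t$,
$$0\le R\big((te+f)h(te+f)\big)=t^2R(ehe)+tY+R(fhf).$$
Compress by $\bar e$, divide by $|t|$ and let $t\to0^\pm$: this gives $\bar eY\bar e=0$. Doing the same with $1-\bar e$ and $t\to\pm\infty$ gives $(1-\bar e)Y(1-\bar e)=0$. Thus $Y=\bar eY+Y\bar e$, and \eqref{E:module} holds for $a=e$ with $J(e)=\bar e$.

For $a=a^*$, at most one self-adjoint element of $\bar1\N\bar1$ can serve as $J(a)$ in \eqref{E:module}. Indeed, the difference $D$ of two such elements anticommutes with each $R(h)\ge0$. So it commutes with $R(h)^2$, and hence with $R(h)$. Then $DR(h)=0$ for all $h$, and $D=0$.

For existence, put $J(\sum t_ie_i)=\sum t_i\bar e_i$ when the $e_i$ are finitely many orthogonal projections. This has norm at most $\max|t_i|$, so we may define $J(a)$ by approximating $a$ uniformly by step functions of $a$. Uniqueness makes $J$ real-linear, and $J(a^2)=J(a)^2$ by construction. Now complexify.
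\end{proof}

\begin{proposition}\label{P:pos}
Let $R:\M_*\to\N_*$ be positive and separating, with $\|R(\varphi)\|=\|\varphi\|$ for $\varphi\ge0$. Then $R(\varphi)=\varphi\circ J^{-1}\circ P$, where $J$ is a normal Jordan *-monomorphism, $P$ is a normal positive projection onto $J(\M)$, and $P(1)=J(1)=\bigvee_{\varphi\ge0}s(R(\varphi))$.
\end{proposition}

\begin{proof}
Take $J$ from Lemma \ref{L:jordan}. The adjoint $\Phi=R^*:\N\to\M$ is normal, positive and unital, and it is faithful on $J(1)\N J(1)$ because $J(1)=\bar1$. Since $R$ preserves $\operatorname{tr}$, applying $\operatorname{tr}$ to \eqref{E:module} gives $\Phi\circ J=\mathrm{id}$. In particular $J$ is injective. If $0\le a_i\nearrow a$, then $\Phi$ kills the positive element $J(a)-\sup J(a_i)$, so $J$ is normal. Put $P=J\circ\Phi$.
\end{proof}

To an $L^p$ isometry $T$ we attach its self-adjoint \textbf{dilation} $S:L^p(\M)\to L^p(M_2(\N))$,
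$$S(x)=\begin{pmatrix}0&T(x)\\T(x^*)^*&0\end{pmatrix},\qquad\text{so that}\qquad
|S(h)|=\begin{pmatrix}|T(h)^*|&0\\0&|T(h)|\end{pmatrix}\quad(h\ge0).$$
It is separating by Theorem \ref{T:clarkson}.

\begin{lemma}\label{L:w}
If $h\mapsto|S(h)|$ is additive on $L^p(\M)_+$, there is a partial isometry $w\in\N$ with $T(h)=w|T(h)|$ for all $h\ge0$ and $w^*w=\bigvee_{h\ge0}s(|T(h)|)$.
\end{lemma}

\begin{proof}
The maps $h\mapsto S(h)_\pm=\frac12(|S(h)|\pm S(h))$ are additive and positive. So along the directed set $L^p(\M)_+$, the supports of $S(h)_\pm$ increase to orthogonal projections $q_\pm$. With $W=q_+-q_-$ we have $S(h)=W|S(h)|$ and $W^2=\bigvee s(S(h))$. Also $W$ is the strong limit of the off-diagonal matrices $\operatorname{sgn}S(h)$. Hence $W=\left(\begin{smallmatrix}0&w\\w^*&0\end{smallmatrix}\right)$, and this $w$ works.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}(1)]
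Let $p=1$, $x=S(\varphi)$ and $y=S(\psi)$, with $\varphi,\psi\ge0$. In the decomposition $x+y=(x_++y_+)-(x_-+y_-)$, the norms of the two terms add up to $2\|\varphi\|+2\|\psi\|=\|x+y\|$. So this is the Jordan decomposition, and $|x+y|=|x|+|y|$. Lemma \ref{L:w} now supplies $w$, and Proposition \ref{P:pos} applies to the linear extension of $\varphi\mapsto|T(\varphi)|$.
\end{proof}

\section{$L^p$ isometries, $p>1$}\label{S:p}

A separating map $S$ on $L^p(\M)$ can be transported to any exponent $r\in[1,\infty)$ by
$$S_r(k)=|S(k^{r/p})|^{p/r},\qquad k\in L^r(\M)_+.$$
The map $S_r$ takes values in the positive cone of an $L^r$ space. It is positively homogeneous, additive on orthogonal pairs, and continuous by Theorem \ref{T:cont}.

\begin{proposition}\label{P:crit}
Let $T$ be an $L^p$ isometry with dilation $S$. If $S_1$ and $S_p$ are additive, then $T$ is typical, with $P(1)=J(1)$. For positive $T$, additivity of $S_1$ is enough.
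\end{proposition}

\begin{proof}
The lower right entry of $S_1(\varphi)$ is $|T(\varphi^{1/p})|^p$. Its linear extension satisfies the hypotheses of Proposition \ref{P:pos}, so $|T(\varphi^{1/p})|=(\varphi\circ J^{-1}\circ P)^{1/p}$. If $T$ is positive, take $w=J(1)$. Otherwise take $w$ from Lemma \ref{L:w}.
\end{proof}

\begin{definition}[\cite{W}, \cite{S1}]
A \textbf{continuous finite measure} (c.f.m.) on $L^r(\M)_+$ is a continuous, positively homogeneous function $\rho:L^r(\M)_+\to[0,\infty)$ which is additive on orthogonal pairs. We say that $\M$ has \textbf{EP$r$} if all such functions are additive.
\end{definition}

The definition in \cite{S1} also asks for a bound $\rho(k)\le C\|k\|$. This follows from homogeneity and continuity at $0$.

\begin{proof}[Proof of Theorem \ref{T:main}(2)]
Composing $S_r$ with a positive linear functional gives a c.f.m., and such functionals separate points. So EP$r$ makes $S_r$ additive. Apply Proposition \ref{P:crit}.
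\end{proof}

\section{EP$p$ algebras}\label{S:ep}

\begin{definition}[\cite{S1}]
A \textbf{paving} of $\M$ is an increasing net of von Neumann subalgebras $\M_\alpha$, with units $1_\alpha$ and $\sigma$-weakly dense union, together with normal conditional expectations $E_\alpha:\M\to\M_\alpha$ such that $s(E_\alpha)=1_\alpha$ and $E_\alpha E_\beta=E_\alpha$ for $\alpha\le\beta$. If the $\M_\alpha$ can be chosen semifinite, $\M$ is called \textbf{AS}.
\end{definition}

We use two standard results. First, $\varphi^{1/p}\mapsto(\varphi\circ E_\alpha)^{1/p}$ extends to a linear isometry $L^p(\M_\alpha)\to L^p(\M)$ which preserves the supports of positive elements. (See \cite[Section 2]{JX}; one reduces to the faithful $\sigma$-finite case by cutting down to the supports of the functionals involved.) The second is the Mackey--Gleason theorem \cite{G,Ch,Y2,BW2}: on a von Neumann algebra without a type $\mathrm I_2$ summand, a nonnegative real function on the projections which is additive on orthogonal pairs extends to a positive linear functional.

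The next lemma goes back to Watanabe, as recorded in \cite{S1}. The martingale argument in its proof is Tsukada's \cite{Ts}, in the form sketched in \cite{S1}.

\begin{lemma}\label{L:ep} Let $1\le p<\infty$.
\begin{enumerate}
\item A finite algebra without a type $\mathrm I_2$ summand has EP$p$.
\item An algebra paved by algebras with EP$p$ has EP$p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho$ be a c.f.m. on $L^p(\M)_+$.

(1) Any two elements of $L^p(\M)$ live on a central summand with a faithful normal finite trace $\tau$, so assume that $\M$ has one. The function $e\mapsto\rho(e\tau^{1/p})$ extends to a positive linear functional $\mu$. Then $\rho(a\tau^{1/p})=\mu(a)$ for positive $a$ with finite spectrum, and by continuity for all $a\in\M_+$. So $\rho$ is additive on a dense subcone, and hence everywhere.

(2) Suppose $E_\beta(x)=0$ for all $\beta$. For $a\in\M_\gamma$ and $\delta\ge\beta,\gamma$ we get $E_\beta(ax)=E_\beta(aE_\delta(x))=0$. By density $E_\beta(x^*x)=0$, so $x1_\beta=0$ for all $\beta$, and $x=0$. Thus the functionals $\psi\circ E_\beta$ form a dense subspace of $\M_*$. Each is fixed by $E_\alpha$ for large $\alpha$, so $\varphi\circ E_\alpha\to\varphi$ for every $\varphi\in\M_*$. For $\varphi\ge0$ it follows that $(\varphi\circ E_\alpha)^{1/p}\to\varphi^{1/p}$. Since $\rho$ is additive on the copy of each $L^p(\M_\alpha)_+$, continuity finishes the proof.
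\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}(3)]
The paving algebras may have type $\mathrm I_2$ summands even though $\M$ has none. To avoid these we tensor with $M_3$, as \cite{S1} does in the hyperfinite case. If $\B$ is semifinite, then $\B\otimes M_3$ is paved by the corners $e\B e\otimes M_3$, with $e$ a finite projection. So $\B\otimes M_3$ has EP$p$ by Lemma \ref{L:ep}. As $\M\otimes M_3$ is paved by such algebras, it too has EP$p$.

Write $\M=\M_f\oplus\M_\infty$, with $\M_f$ finite and $\M_\infty$ properly infinite. By orthogonal additivity, a direct sum of two algebras has EP$p$ exactly when both summands do. Lemma \ref{L:ep}(1) covers $\M_f$, while $\M_\infty\cong\M_\infty\otimes M_3$ is a summand of $\M\otimes M_3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}(4)]
A semifinite algebra paves itself. A direct sum is paved by direct sums of paving algebras, and $\M\bar\otimes\B$ is paved by the algebras $\M_\alpha\bar\otimes\B$. The two remaining cases are published theorems, quoted for the same purpose in \cite{S1}.

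A type $\mathrm{III}_0$ factor with separable predual is paved by a sequence of type $\mathrm{II}_\infty$ algebras (\cite[8.3]{HS}, based on \cite[5.3.6]{C}).

A hyperfinite algebra, that is, one generated by an increasing sequence of finite-dimensional subalgebras, is countably generated. It is therefore a direct sum of algebras with separable predual, and we need only consider a summand of type III. Such an algebra has a faithful normal state $\varphi$ and an increasing sequence of type I subalgebras with dense union, each the range of a $\varphi$-preserving normal conditional expectation (\cite{JRX}; see also \cite[Lemma 3.1]{GHZ}). These expectations form a paving, since a $\varphi$-preserving expectation onto a given subalgebra is unique.
\end{proof}

This completes the proof of Theorem \ref{T:main}.

\section{Additivity without the extension property}\label{S:auto}

The maps $S_r$ come from a linear map, and this alone makes them additive.

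\begin{theorem}\label{T:add}
If $S:L^p(\M)\to L^p(\N)$ is separating and $1\le p,r<\infty$, then $S_r$ is additive.
\end{theorem}

With Proposition \ref{P:crit}, this gives Theorem \ref{T:all}(1). The idea is that on an off-diagonal corner, $S$ splits into two maps which respect left and right supports separately. (Compare the splitting of Jordan homomorphisms in \cite{JR}, and the use of corners in \cite{S2}.) Such maps are bimodule maps, and we treat them first. The periodicity argument in the next proof is a version of the fact that an analytic generator determines its group \cite{CZ}.

\begin{lemma}\label{L:bimod}
Let $V:L^p(\M)\to L^p(\N)$ be bounded and either linear or conjugate-linear. Suppose that
$$x^*y=0\ \Rightarrow\ V(x)^*V(y)=0,\qquad xy^*=0\ \Rightarrow\ V(x)V(y)^*=0.$$
Then $k\mapsto|V(k^{r/p})|^{p/r}$ is additive on $L^r(\M)_+$.
\end{lemma}

\begin{proof}
\emph{Step 1: $V$ is a bimodule map.} For a projection $e$, let $\pi(e)$ be the join of the right supports of the elements of $V(L^p(\M)e)$. Orthogonal projections go to orthogonal projections, so $V(xe)=V(x)\pi(e)$. An element $A\in\pi(1)\N\pi(1)$ is determined by the products $V(x)A$. As in Lemma \ref{L:jordan}, $\pi$ therefore extends to a bounded *-preserving map on $\M$ with $V(xa)=V(x)\pi(a)$, linear or conjugate-linear according as $V$ is. This identity makes $\pi$ multiplicative. It also makes $\pi$ normal, since $0\le a_i\nearrow a$ implies $xa_i\to xa$. Left supports give a second such map $\lambda$, and
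$$V(axb)=\lambda(a)V(x)\pi(b).$$
For $h\ge0$, density of $\M h$ in $L^p(\M)s(h)$ shows that $|V(h)|$ has support $\pi(s(h))$.

\emph{Step 2: $V$ respects powers.} Let $h,g\in L^p(\M)_+$, $H=|V(h)|$, $G=|V(g)|$ and $\theta>0$. We claim that for $b\in s(h)\M s(g)$,
\begin{equation}\label{E:power}
h^\theta=bg^\theta\quad\Longrightarrow\quad H^\theta=\pi(b)G^\theta.
\end{equation}
Assume the left side; in particular $s(h)\le s(g)$. For a positive operator $K$, write $K_n^z$ for the bounded operator $K^z\chi_{[1/n,n]}(K)$. Let $\gamma_m$ be the centered Gaussian density of variance $1/m$, extended to an entire function, and define elements of $s(h)\M s(g)$ by
$$c_m(z)=\int_{\mathbb R}\gamma_m(t+iz)\,h^{it}g^{-it}\,dt,\qquad b_m=\int_{\mathbb R}\gamma_m(t)\,h^{it}bg^{-it}\,dt.$$
Then $c_m(0)\to s(h)$ and $b_m\to b$ $\sigma$-weakly. Fix $m$ and write $c=c_m$. This function is entire and bounded on vertical strips. We have $h_n^0c(z)g_n^0=h_n^zc(0)g_n^{-z}$ for imaginary $z$, hence for all $z$. Since $n$ is arbitrary,
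\begin{equation}\label{E:shift}
h^uc(z)=c(z+u)g^u,\qquad u>0.
\end{equation}
The assumption gives $h^\theta c(0)=b_mg^\theta$, so $c(\theta)=b_m$.

Apply $V$ to $hc(z)=c(z+1)g$ and to the adjoint of $hc(z+1)=c(z+2)g$. This yields
$$V(h)\pi(c(z))=\lambda(c(z+1))V(g),\qquad V(h)^*\lambda(c(z+1))=\pi(c(z+2))V(g)^*.$$
Together these say that $H^2\pi(c(z))=\pi(c(z+2))G^2$. Hence the entire function
$$F(z)=H_n^{-z}\,\pi(c(z))\,G_n^z$$
has period $2$. (If $\pi$ is conjugate-linear, use $c(\bar z)$ in place of $c(z)$ here.) It is bounded on the strip $0\le\operatorname{Re}z\le2$, so it is constant by Liouville's theorem. The equality $F(\theta)=F(0)$ reads
$$H_n^0\,\pi(b_m)\,G_n^\theta=H_n^\theta\,\pi(c_m(0))\,G_n^0.$$
Letting $m\to\infty$, we find that $X=\pi(b)G^\theta-H^\theta$ satisfies $H_n^0XG_n^0=0$ for all $n$. By Step 1, $X=s(H)Xs(G)$. So $X=0$, which proves \eqref{E:power}.

\emph{Step 3.} Let $k=k_1+k_2$ in $L^r(\M)_+$. Write $k_j^{1/2}=b_jk^{1/2}$ with $b_j\in s(k_j)\M s(k)$; then $b_1^*b_1+b_2^*b_2=s(k)$. Apply \eqref{E:power} with $g=k^{r/p}$, $h=k_j^{r/p}$ and $\theta=p/2r$:
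$$\sum_{j=1}^2|V(k_j^{r/p})|^{p/r}=G^\theta\pi(b_1^*b_1+b_2^*b_2)G^\theta=G^{2\theta}=|V(k^{r/p})|^{p/r}.\qedhere$$
\end{proof}

\begin{lemma}\label{L:corner}
Let $S$ be separating, $e\perp f$, $\xi\in fL^p(\M)e$ and $Z=S(\xi)$. Then
$$Z=\bar fZ\bar e+\bar eZ\bar f,\qquad Z^2=0,\qquad Z^*Z+ZZ^*=S(|\xi|)^2+S(|\xi^*|)^2.$$
\end{lemma}

\begin{proof}
For self-adjoint $x$, the elements $S(x_+)$ and $S(x_-)$ are orthogonal. So $S(x)$ commutes with $S(|x|)$ and has the same square.

Put $h=|\xi|$, $g=|\xi^*|$ and $y=\zeta\xi+\bar\zeta\xi^*$, where $\zeta$ is a scalar of modulus one. Let $H,G,Y$ be their images under $S$; note that $HG=0$. From $y^2=h^2+g^2$ and $yh=gy$ we get $|y|=h+g$ and $|y+h-g|=\sqrt2\,(h+g)$. Therefore
$$Y^2=H^2+G^2,\qquad Y(H+G)=(H+G)Y,\qquad(Y+H-G)^2=2(H^2+G^2).$$
The first and third equations show that $Y$ anticommutes with $H-G$. Combined with the second, this gives $YH=GY$ and $YG=HY$. As $s(Y)=s(H)+s(G)$, it follows that $Y=s(G)Ys(H)+s(H)Ys(G)$, and so $Y=\bar fY\bar e+\bar eY\bar f$.

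Now $Y=\zeta Z+\bar\zeta Z^*$. The three assertions follow by comparing coefficients of powers of $\zeta$ in this last identity and in $Y^2=H^2+G^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:add}]
We first prove additivity on two kinds of corners $eL^r(\M)_+e$.

(a) \emph{Suppose $e\precsim1-e$.} Choose $v$ with $v^*v=e$ and $f=vv^*\perp e$. For $x\in eL^p(\M)e$ put
$$V(x)=\bar f\,S(vx)\,\bar e,\qquad V'(x)=\bar f\,S(vx)^*\,\bar e.$$
If $vx$ has left support $f_0$ and right support $e_0$, then Lemma \ref{L:corner} places both $V(x)$ and $V'(x)$ in $\bar f_0L^p(\N)\bar e_0$. So $V$ and $V'$ satisfy the hypotheses of Lemma \ref{L:bimod}.

For $h\in eL^p(\M)_+e$, apply Lemma \ref{L:corner} to $\xi=vh$. We have $Z=V(h)+V'(h)^*$, and $Z^2=0$ says that $V(h)$ and $V'(h)$ are orthogonal. Compressing the third identity by $\bar e$ gives $S(h)^2=|V(h)|^2+|V'(h)|^2$. The two terms are orthogonal, so
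$$|S(h)|^{p/r}=|V(h)|^{p/r}+|V'(h)|^{p/r}.$$
Lemma \ref{L:bimod} now gives additivity.

(b) \emph{Suppose $e\M e$ has a faithful normal finite trace $\tau$.} Here we follow Yeadon \cite{Y1}. Put $K=S(\tau^{1/p})$. Let $a=\sum t_ie_i$, where $t_i\ge0$ and the $e_i$ are finitely many orthogonal projections with sum $e$. Then $K$ is the orthogonal sum of the $K_i=S(e_i\tau^{1/p})$, and $S_r(a\tau^{1/r})=\sum t_i|K_i|^{p/r}$. Thus $S_r(a\tau^{1/r})$ is supported under $s(K)$, and
$$S_r(a\tau^{1/r})\,K=S(a\tau^{1/p})\,|K|^{p/r}.$$
By continuity both statements hold for all $a\in(e\M e)_+$. The right side is additive in $a$, and $K$ can be cancelled. So $S_r$ is additive on a dense subcone of the corner, and hence on the whole corner.

Since $S_r$ is additive on orthogonal pairs, we may assume that $\M$ is finite or properly infinite. In the finite case, any two elements lie in a corner of type (b). In the properly infinite case, choose projections $e_n\nearrow1$ with $1-e_n\sim1$. Then (a) applies to each $e_n$, and $e_nke_n\to k$ for all $k\in L^r(\M)$. Continuity of $S_r$ finishes the proof.
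\end{proof}

\section{Isometries from Jordan maps and projections}\label{S:converse}

\begin{proof}[Proof of Theorem \ref{T:all}(2)]
The map $\Phi=J^{-1}\circ P$ is normal, positive and unital. Both $\Phi$ and $J$ are contractions and $\Phi\circ J=\mathrm{id}$, so $\varphi\mapsto\varphi\circ\Phi$ is a positive $L^1$ isometry, and in particular separating. By Theorem \ref{T:add}, $\varphi^{1/p}\mapsto(\varphi\circ\Phi)^{1/p}$ is additive. Its linear extension $R$ is positive and separating, and preserves the norms of positive elements.

Let $a\in\M$ be self-adjoint. Lemma \ref{L:jordan} gives a self-adjoint $A\in\N$ with $R(ax+xa)=AR(x)+R(x)A$. Put $u=\exp(ia)$ and $U=\exp(iA)$. Exponentiating, we get $R(uxu)=UR(x)U$. So for $h\ge0$,
$$\|R(u^2h)\|=\|UR(uhu^*)U\|=\|h\|.$$
Every unitary has the form $u^2$. Hence $R$ preserves the norm of any $x$ whose polar part extends to a unitary. Such $x$ are dense: on the finite summand every $x$ qualifies, and on the properly infinite summand so does each $e_nxe_n$, with $e_n$ as above. Thus $R$ is an isometry. Finally $\Phi(1-J(1))=0$, so the range of $R$ lies in $J(1)L^p(\N)$, where left multiplication by $w$ is isometric.
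\end{proof}

\section{Conclusion}

By Theorem \ref{T:all}, the $L^p$ isometries between arbitrary von Neumann algebras are exactly the maps \eqref{E:typical} with $P(1)=J(1)$. The proof uses the isometric property mainly through preservation of orthogonality, and it needs no exception for type $\mathrm I_2$. It does not decide whether every algebra without a type $\mathrm I_2$ summand has EP$p$, because Lemma \ref{L:corner} relies on a linear map that a general c.f.m. does not provide. That question is no longer needed for the classification of isometries.

\end{document}
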